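# Naked singularities from smooth data for the Einstein–Vlasov system

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every particle mass m ≥ 0 we construct spherically symmetric, asymptotically flat data for the Einstein–Vlasov system, with a smooth compactly supported distribution function, whose development has a naked singularity. The same solutions blow up in finite Schwarzschild time. Thus large-data global existence in Schwarzschild coordinates is false.

## 1. Introduction

The Einstein–Vlasov system couples $G_{\alpha\beta}=8\pi\int f\,p_\alpha p_\beta\,d\mathrm{vol}_p$ to a density $f\ge0$ on the mass shell $g(p,p)=-m^2$ that is constant along geodesics. In spherical symmetry let $r$ be the area radius and $\mu=1-|\nabla r|^2$, so that $r\mu/2$ is the Hawking mass.

Two related questions have remained open. Do all regular spherically symmetric data give global solutions in Schwarzschild coordinates (see [1])? Can such data form a naked singularity (see [17, §1])?

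**Previous results.** Small data disperse, by Rein–Rendall [15] for $m>0$ and Dafermos [9] for $m=0$. A first singularity in Schwarzschild coordinates must occur at the centre, by Rein–Rendall–Schaeffer [16]; see also [1, 10]. Some large data form black holes [2].

The closest results on naked singularities concern massless particles and non-smooth data. Martín-García and Gundlach [13] found, partly numerically, self-similar solutions with unbounded $f$. Rendall and Velázquez [17, 18] constructed solutions in which $f$ is a singular measure. Their asymptotically flat examples have "veiled" singularities, which form only after infinite time for distant observers. They left smooth data and massive particles open.

Naked singularities are known for other matter models, including dust [4], scalar fields of limited regularity [5], perfect fluids [11], and scalar fields in 2+1 dimensions [8].

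We answer both questions.

**Theorem.** Let $m\ge0$ and $\mu_0>0$. There are smooth spherically symmetric Einstein–Vlasov data on $\mathbb R^3$, flat near the centre and Schwarzschild outside a compact set, with $0\le\mu\le\mu_0$ and $f\in C_c^\infty$ (supported away from $p=0$ if $m=0$), whose maximal future development has the following properties.

1. Everywhere $\mu<1$. Every outgoing radial light ray is future complete and reaches $r=\infty$.
2. Future null infinity is incomplete.
3. The central geodesic has finite length. The Kretschmann scalar is at least $r^{-4}$ along a timelike curve of finite length on which $r\to0$.
4. In Schwarzschild coordinates, with time normalised at infinity, the curvature becomes unbounded in finite time.

Statement 2 is meant in Christodoulou's sense [7]: the ingoing null geodesics issuing from a fixed outgoing cone, normalised by parallel transport along that cone, have bounded affine length as $r\to\infty$. The data are specially prepared, and we make no claim about generic data.

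**Method.** Our construction resembles the blow-up argument of Calogero and Rein [3] for the repulsive Nordström–Vlasov system. There a conformal factor amplifies the matter along characteristics, the feedback reduces to an ODE, and the ODE solution is placed in a causally closed region. We use the area radius as conformal factor, and our ODE solutions are scale-invariant rather than homogeneous. As in their one-dimensional argument, the force is an integral of the matter along null lines.

Our profiles are two-stream measure solutions of the type introduced in [17]. The new observation is that, along a family of such profiles, the rate $\gamma$ at which light rays separate from the past light cone of the singularity tends to zero. We move slowly along this family. The matter needed at scale $e^{-k}$ then has initial weight $e^{-2k}$, but needs initial resolution only $e^{-o(k)}$. This makes the data smooth.

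Blueshift amplification is also central in [6, 14], and beams are prescribed at their turning points in [12].

## 2. The equations

We write
$$g=r^2\left(-U\,ds^2-2\,ds\,dz+d\omega^2\right),\qquad r=e^{-s}/\rho .$$
The level sets of $s$ are outgoing light cones. Define $a,h$ by
$$\rho_z=-a\rho,\qquad U_z=-2h, \tag{1}$$
and put $b=Ua-2\partial_s\log r$. Then $1-\mu=ab$.

Minkowski space, with retarded time $u=-e^{-s}$, is given by $\rho=b=1/a=1-z$, $U=z^2-1$, $h=-z$. Its centre is at $z=-\infty$. Our solutions agree with it for $z\le-2$, that is, for $r\le|u|/3$. Thus
$$(\rho,U,a,b,h)=(3,3,\tfrac13,3,2)\quad\text{at }z=-2. \tag{2}$$

For a particle with angular momentum $L$ put
$$P=-p_z,\qquad w=P/L,\qquad \ell=\log L,\qquad \nu=m^2r^2/P^2 .$$
The Hamiltonian $-p_s=\frac12\big(UP+(L^2+m^2r^2)/P\big)$ gives, with a dot denoting $d/ds$,
$$\dot z=\tfrac12(w^{-2}-U+\nu),\qquad \dot w/w=-h+a\nu,\qquad \dot\ell=0. \tag{3}$$
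This flow preserves $dz\,dw\,d\ell$. The momentum volume element is $2\pi r^{-2}L\,dL\,dP/P$. Set $F=8\pi^2L^4f$ and
$$(\sigma_1,\sigma_2,\sigma_3)=e^{2s}\iint(w,\,w^{-1},\,\nu w)\,F\,dw\,d\ell,\qquad A_i(s,z)=\int_{-2}^z\sigma_i\,dz'.$$

Let $\mathrm{tr}_2$ be the trace over the $(s,z)$ directions. Then
$$4\pi T_{zz}=\rho^2\sigma_1,\qquad -4\pi r^2\mathrm{tr}_2T=\rho^2(\sigma_2+\sigma_3),\qquad -4\pi r^2\mathrm{tr}\,T=\rho^2\sigma_3,$$
$$G_{zz}=2(a^2-a_z),\qquad r^2\mathrm{tr}_2G=2(b_z+2ab-1),\qquad r^2\mathrm{tr}\,G=6(b_z+ab)-2h_z-2.$$
Hence $Y=(a,b,h)$ satisfies
$$\begin{aligned}a_z&=a^2-\rho^2\sigma_1,\\ b_z&=1-2ab-\rho^2(\sigma_2+\sigma_3),\\ h_z&=2-3ab-\rho^2(3\sigma_2+2\sigma_3).\end{aligned}\tag{4}$$
The *reduced system* consists of (1), (2), (4) and the transport of $f$ by (3), with $b$ treated as an independent unknown.

**Lemma 1.** A smooth solution of the reduced system that is flat near the centre solves the Einstein–Vlasov system.

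*Proof.* The tensor $\mathcal E=G-8\pi T$ is divergence free, and $\mathcal E_{zz}=0$. With $\Delta=Ua-2\partial_s\log r-b$, the formulas above give
$$r^2\mathrm{tr}_2\mathcal E=2(\Delta_z+2a\Delta),\qquad r^2\mathrm{tr}\,\mathcal E=6(\Delta_z+a\Delta).$$
The $z$-component of $\operatorname{div}\mathcal E=0$ is
$$\tfrac12\partial_z(r^2\mathrm{tr}_2\mathcal E)=ar^2(\mathrm{tr}\,\mathcal E-\mathrm{tr}_2\mathcal E).$$
This is a homogeneous second-order ODE for $\Delta$, so $\Delta=0$. The $s$-component then reads $\partial_z(r^2\mathcal E_{ss})=0$. Hence $\mathcal E=0$. ∎

**Lemma 2 (local theory).** Let $f|_{s=0}$ be smooth and supported in $z>-2$, with $P^{\pm1}$ and $L$ bounded on its support. Suppose (4) is solvable at $s=0$ up to $z=\Gamma(0)$.

Then there is a smooth solution on a region $\{0\le s<S,\ z\le\Gamma(s)\}$, where $\dot\Gamma=-U/2$. It continues as long as the matter stays in $z\ge-2$ and $Y,U,\rho^{\pm1},P^{\pm1}$ stay bounded there. In any subregion $z\le Z(s)$ that particles can only leave, it is unique among solutions with $f$ and $P^{\pm1}$ bounded and $Y$ Lipschitz in $z$.

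*Proof.* The system has the structure of the one-dimensional Vlasov–Poisson system. Since $f$ is transported, the stated bounds control the $\sigma_i$. By (4) they control the Lipschitz norm of the characteristic vector field in $(z,P,p_\perp)$, where $|p_\perp|=L$.

Likewise, $N+1$ phase-space derivatives of this field are controlled by $N$ derivatives of $f$, and the difference of two fields is controlled by the sup norm of the difference of the densities. The usual iteration and Gronwall estimates therefore give existence, uniqueness and continuation.

To run the iteration, extend the data smoothly past $\Gamma$ and cut off the fields further out. This does not affect $z\le\Gamma$, because (4) is integrated from the left and $\dot z\ge-U/2$. ∎

We also use $n=a\rho=-\rho_z$ and $M=\mu/\rho$. They satisfy
$$n_z=-\rho^3\sigma_1,\qquad M_z=n(\sigma_2+\sigma_3)+(1-\mu)\rho^2\sigma_1/n. \tag{5}$$
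For a solution with $n>0$,
$$g=-(1-\mu)n^{-2}du^2-2n^{-1}du\,dr+r^2d\omega^2. \tag{6}$$

The substitution $f\mapsto\lambda^{-4}f(x,p/\lambda)$ preserves $g$ and multiplies $m$ by $\lambda$. It therefore suffices to treat all sufficiently small $m\ge0$.

## 3. Self-similar profiles

A *profile* of amplitude $D\ge0$ consists of $s$-independent fields and a solution $(\bar z,\bar w)(\theta)$ of (3) with $\nu=0$ and $(\bar z,\bar w)(0)=(-2,1/\sqrt3)$. The fields must satisfy (1), (2), (4) with
$$\bar A_{1,2}(z)=D\int e^{2\theta}\,\bar w(\theta)^{\pm1}\,\mathbf 1_{\{\bar z(\theta)\le z\}}\,d\theta,\qquad \bar A_3=0. \tag{7}$$
Thus particles turn around at time $t$, carry weight $De^{-2t}dt$, and have *age* $\theta=s-t$. Bars denote profile quantities.

**Proposition 3.** There is $D_*\in(0,\infty)$ and, for each $0\le D<D_*$, a profile on a bounded interval $[-2,z_\infty)$ and a point $z_H\in(-2,z_\infty)$ with the following properties. The fields and the $\bar A_i$ are continuous in $(D,z)$, and $z_H$ is continuous in $D$.

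(a) We have $\bar a,\bar b>0$ and $|\bar h|\le2$, with $\bar h>0$ on $[-2,z_H]$. Also $\bar U>0$ for $z<z_H$ and $\bar U<0$ for $z>z_H$.

(b) The number $\gamma=\bar h(z_H)$ lies in $(0,1]$. As $D\uparrow D_*$, we have $\gamma\to0$ and $\bar\mu(z_H)\to2/3$.

(c) The only critical point of $\bar z$ is a nondegenerate minimum at $\theta=0$. It tends to $z_H$ as $\theta\to-\infty$ and reaches $z_\infty$ at finite positive age. There $\bar\rho\to0$, while $\bar n^{-1},\bar M,\bar w^{\pm1}$ stay bounded.

(d) The function $\bar h$ is locally Lipschitz in $\sqrt{z+2}$, and $(\bar z,\bar w)$ is the only massless trajectory in $z\ge-2$ through $(-2,1/\sqrt3)$.

*Proof.* We omit bars.

**Reduction to an ODE.** Along the trajectory $Uw+1/w=2\sqrt3$. Write $U=3(1-v^2)$, $v_\pm=\pm v$, and $\alpha_\pm=1/(3(1+v_\pm))$. On the outgoing (+) and ingoing (−) branches,
$$1/w=\sqrt3(1+v_\pm),\qquad d\theta_\pm/dz=\alpha_\pm/v_\pm .$$
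Put $j_\pm=\pm\sqrt3D\rho^2e^{2\theta_\pm}$ and $j=j_++j_-$. Then (7) says
$$\rho^2\sigma_1=\sum j_i\alpha_i^2/v_i,\qquad \rho^2\sigma_2=\sum j_i/(3v_i).$$

We set $y=1+Ua$, $b=y+1$, $h=y-j$, and solve
$$U_z=-2h,\qquad a_z=a^2-\sum j_i\alpha_i^2/v_i,\qquad (j_i)_z=2j_i(\alpha_i/v_i-a). \tag{8}$$
Let $Q=a(b+2j)-1+2\sum j_i\alpha_i$. Using $(\alpha_i)_z=-\alpha_i^2h/v_i$ and $U\alpha_i=1-v_i$, we find
$$Q_z=\sum\frac{4j_i\alpha_i}{v_i}\big[(1-y)\alpha_i+a(1-v_i)\big]=0.$$
The differences between the two sides of the last two equations of (4) are $Q$ and $2Q$. Since $Q(-2)=0$, a solution of (8) gives a profile.

**The region $U>0$.** Put $dz=Uv\,dx$ and $v=\tanh\chi$. Then (8) becomes the regular system
$$\chi'=h,\qquad j_\pm'=2j_\pm(\pm1-yv),\qquad a'=U(va^2-j_+\alpha_+^2+j_-\alpha_-^2),$$
with $\chi=0$, $a=1/3$, $j_\pm=\pm9\sqrt3D$ at $x=0$. Also $\theta_\pm'=\pm1-v$ and $j_-=-e^{-4x}j_+$. With $p=v(j_+-j_-)=vj\coth2x$, the identity $Q=0$ and the equation for $h$ give
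$$y^2+2jy=1+U+2p,\qquad h'=v\big[2U-3(y^2-1)-Up/v^2\big]. \tag{9}$$

On any interval $[0,x_1]$ where $h\ge0$, the following four facts hold.

*(i) We have $\chi\le2x$, $vj\le p\le j\le y$, and $1<y\le2$.* By (9), $y$ stays positive. As long as $\chi\le4x$ we have $p\le2j$, so (9) gives $y\le2$ and hence $\chi\le2x$. Since $\chi'(0)=2$, this closes by continuity, and $p\le j$ follows. If $y\le1$, then $j\le1$, and
$$(y-1)(y+1+2j)=U+2p-2j\ge(1-v)(3+3v-2j)>0,$$
a contradiction. In particular, the solution continues as long as $h\ge0$.

*(ii) If $x_1\ge1$, then $D$ is bounded by an absolute constant.* Indeed, $2\ge j(1)\ge9\sqrt3De^{-2}(1-e^{-4})$.

*(iii) If $h=0$ and $0<v<1$, then $h'<0$.* Here $j=y$ and $p\ge vy$, so
$$q(y):=3y^2-2vy-4+3v^2\ge0,\qquad h'\le(3-v^2)(y_1-y),\qquad y_1=\frac{v(5-3v^2)}{3-v^2}.$$
We have $q(0)<0$ and
$$q(y_1)=\frac{12(1-v^2)^2(2v^2-3)}{(3-v^2)^2}<0.$$
Hence $y>y_1$.

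*(iv) There is an absolute constant $K$ such that, when $\chi(x)\ge1$,*
$$|h(\tilde x)^2-h(x)^2|\le Ke^{-2\chi(x)}\qquad(x\le\tilde x\le x_1). \tag{10}$$
Indeed, (i) and (9) give $0<y^2-1\le U$, so $|h'|\le Ce^{-2\chi}$. Multiply by $2h=2\chi'$ and integrate.

Call $D$ *good* if $h>0$ for all $x$ and $\gamma:=\lim h>0$. By (10), this holds exactly when $h>0$ up to some point at which $\chi>1$ and $h^2>Ke^{-2\chi}$. The good set is therefore open in $[0,\infty)$. It contains $0$ by (i) and is bounded by (ii). Let $[0,D_*)$ be its component containing $0$.

At $D_*$ we have $h\ge0$ by continuity, and so $h>0$ by (iii). Moreover $\chi\to\infty$. Otherwise $v$ would converge to a point of $(0,1)$ and $h\to0$, since $h$ is integrable and $h'$ is bounded. The computation in (iii) would then give $\limsup h'<0$, which is impossible.

Since $D_*$ is not good, $h^2\le Ke^{-2\chi}$ whenever $\chi>1$. By (10) and continuous dependence,
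$$\limsup_{D\uparrow D_*}\gamma(D)^2\le2Ke^{-2\chi_{D_*}(x)}$$
for every large $x$. Hence $\gamma\to0$.

For $D<D_*$, the following limits as $x\to\infty$ are exponential and locally uniform in $D$:
$$z\to z_H<\infty,\qquad y\to1,\qquad j\to j_H=1-\gamma\in[0,1).$$
Also $\theta_+$ converges and $\theta_-=-2x+O(1)$. Since $\chi=\gamma x+O(1)$, we have $j_-\alpha_-=O(e^{-2x})$, and the integrals (7) converge. Now $Q=0$ gives
$$a(z_H)=\frac{3-j_H}{6(1+j_H)}>\frac16,\qquad \mu(z_H)=\frac{4j_H}{3(1+j_H)}.$$

**The region $U<0$.** Continue (8) past $z_H$ with $j_-=0$. Then $U$ becomes negative. While $U\le0$ we have $v\ge1$ and $\alpha_+/v\le1/6$. Hence $a>1/6$ persists, $j$ is nonincreasing, and $a_z\ge a^2-1/36$.

The function $U$ cannot return to zero, because there $U_z=-2(1-j)<0$. Also $b$ stays positive, since $b_z=1-j/(3v)>0$ when $b=0$. Thus $-2<Ua<0$. So $U$ is bounded, $|h|\le2$, and the solution continues until $a\to\infty$ at a finite $z_\infty$.

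Finally, $n_z/n=-j\alpha_+^2/(va)$ is bounded, so $n$ has a positive limit and $\rho=n/a\to0$. The quantities $\theta_+$ and $w^{\pm1}$ are bounded, and so is $M$ by (5).

**Proof of (d).** Near $z=-2$ the fields are smooth in $x$, and $z+2\sim3x^2$. Elsewhere $h_z$ is locally bounded. Near the turning point, conservation of $Uw+1/w$ determines $z$ from $w$. The scalar equation $\dot w=-hw$ then has a continuous nonvanishing right side, so its solution is unique. ∎

## 4. Construction of smooth data

### Parameters

A *local constant* is a smooth positive function of $D\in[0,D_*)$. Large ones are taken nondecreasing and small ones nonincreasing.

A *schedule* is a smooth nondecreasing function $D(s)<D_*$ that vanishes on $[0,T_0]$ and tends to $D_*$. Here $T_0\ge3$ is an integer. We write $C(s)=C(D(s))$, and similarly $\gamma(s)$ and $\bar Y(s,z)$. Note that $\gamma(s)\to0$.

Only finitely many local constants occur, and all are fixed before the schedule. Taking $T_0$ large and $D'$ smaller than a suitable positive function of $D$, we arrange the following.

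**(S)** Each local constant satisfies $C(s)^{\pm1}=O(\log s)$ as $s\to\infty$, $|\dot C|\le C/4$, and $C(s)\le s/2$ for $s\ge T_0$. It changes by at most a factor 2 over time intervals whose length is one of the local constants. The curves $z^\pm,Z_i$ below move as slowly as required in terms of the local constants.

First choose $C_0$ so that $\bar n^{-1},\bar M,\bar w^{\pm1}$ and the age are at most $C_0/10$ on $[z_H,z_\infty)$.

Next choose smooth functions of $D$,
$$-2<z^-<z_H<z^+<Z_1<Z_2<Z_3<z_\infty .$$
We require $z^+-z^-<1/10$, and that $|\bar h-\gamma|<\gamma/4$ and $|\bar\mu-\bar\mu(z_H)|<1/20$ on $[z^-,z^+]$. We take $\rho_1:=2\bar\rho(Z_1)$ small in terms of $C_0$, as required in Section 6.

Let $\Omega=\{s\ge0,\ -2\le z\le Z_3(s)\}$. Given a continuous $Y=(a,b,h)$ on $\Omega$, extend it constantly in $z$ and define $\rho,U$ by (1), with value 3 at $z=-2$. We use the maximum norm on $\mathbb R^3$. Choose local constants $c$ and then $\delta<1$ so that $|Y-\bar Y|\le\delta$ implies:

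- $a,b,\rho\ge c$, $|h|\le3$ and $|\mu-\bar\mu|\le1/20$ on $\Omega$, where $\mu=1-ab$;
- $h\ge c$ for $z\le z^++\delta$, and $h\le3\gamma/2$ on $[z^--\delta,z^++\delta]$;
- $U\ge c$ on $[-2,z^-]$, and $U\le-c$ on $[z^+,Z_3]$;
- $n^{-1},M\le C_0$ and $\rho_1/4\le\rho\le\rho_1$ at $z=Z_1$.

We also take $\delta|_{D=0}$ as small as needed in terms of $\mu_0$.

Finally, $\eta$ is a local constant much smaller than all of these. It is restricted further in Section 5. The schedule is chosen after $\eta$, and $m$ is chosen last.

Fix a smooth $Y^0(D,z)$ with $|Y^0-\bar Y|\le\delta/4$. Let $\mathcal K$ be the set of continuous $Y$ on $\Omega$ such that $|Y-Y^0|\le\delta/2$ and $Y(s,\cdot)$ has Lipschitz constant at most
$$\Lambda(s)=\Lambda_0(1+s)^{3/2}.$$
The number $\Lambda_0$ is fixed after (16).

The symbol $E(s)$ denotes various nondecreasing functions with $1\le E(s)=e^{o(s)}$. They may depend on the schedule and on $\Lambda_0$, but not on $Y\in\mathcal K$, the particle, or $m\le1$.

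### Guides

Fix $Y\in\mathcal K$. For $t\ge T_0$ and $\zeta\in[1,2]$, the *guide* is the solution of (3) with $\nu=0$ and
$$z(t)=-2+\zeta\eta(t),\qquad w(t)=1/\sqrt3 .$$
We stop it when it reaches $Z_3$.

**Lemma 4.** There is a local constant $\Theta$, independent of $\eta$, with the following properties. Every guide exists back to $s=0$. For $s\le t$ it satisfies
$$-2+\eta(t)e^{-3(t-s)}\le z\le z^+,\qquad \dot w/w\le-c.$$
For $s\le t-\Theta(t)$ it lies in $[z^-,z^+]$. For $s\ge t$ it has $\dot z>0$, and it reaches $Z_3$ before time $t+\Theta(t)$.

*Proof.* Since $\dot z\ge c/2$ at $z^+$, the guide stays below $z^+$ in the past. There $w^{-2}\le3e^{-2c(t)(t-s)}$. In particular $\dot z\le(3-U)/2\le3(z+2)$, which gives the lower bound.

Once $w^{-2}\le c(t)/2$, we have $\dot z\le-c/4$ wherever $z\le z^-$. Going backwards, the guide therefore enters $[z^-,z^+]$ in bounded time and stays there.

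In the future, $w^{-2}\ge3$ grows exponentially and $U<3$ until the guide passes $z^+$. After that, $\dot z\ge c/2$. ∎

It follows that along a guide
$$C(t)^{-1}\le w(s)\le C(t)\exp\Big(\tfrac32\int_{\min(s,t)}^t\gamma\Big), \tag{11}$$
with a local constant $C$ independent of $\eta$.

Let $H(s)$ be the supremum of $|h|$ within distance $\delta$ of the guide. Integrating over the part of the guide with $s\le S$, we obtain, uniformly in $t$,
$$\int H\,ds\le\tfrac32\int_0^S\gamma+C(S)=o(S),\qquad \int w^{-1}ds\le C(S). \tag{12}$$
For the second bound, use that $w^{-1}\le\sqrt3$ for $s\le t$ and decays backwards from $\min(S,t)$ at rate at least $c(S)$.

**Lemma 5 (subexponential separation).** Put $\xi=\log w$. Suppose two curves $(z,\xi)$ stay within $\delta$ of a guide and solve the massless equations with error terms whose difference is at most $\phi(s)$. Then their distance $d$ satisfies, for $s_1\le s_2$,
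$$d(s_2)\le E(s_2)\Big(d(s_1)+\int_{s_1}^{s_2}\phi\Big),\qquad d(s_1)\le E(s_2)d(s_2)+\int_{s_1}^{s_2}E\phi .$$

*Proof.* With $w$ evaluated on the guide,
$$|\Delta\dot z|\le H|\Delta z|+Cw^{-2}|\Delta\xi|+\phi,\qquad |\Delta\dot\xi|\le\Lambda|\Delta z|+\phi .$$
By Duhamel's formula it suffices to bound the propagator of the homogeneous comparison system, in either time direction, on subintervals of $[0,S]$. Use the norm $|\Delta z|+\beta|\Delta\xi|$, where
$$\beta=\Lambda(S)^{-1/2}\big(w^{-1}+(1+S)^{-1}\big).$$
Since $|\dot\beta|\le H\beta$, its logarithmic growth rate is at most
$$H+C\Lambda(S)^{1/2}\big(w^{-1}+(1+S)^{-1}\big).$$
By (12), the integral of this rate is $o(S)+O(S^{3/4}\log S)=o(S)$. Finally, $\beta^{\pm1}$ is polynomially bounded in $S$. ∎

### Particles

For $\lambda\in[1,2]$ put $L=\lambda/w(0)$, where $w$ belongs to the guide $(t,\zeta)$. The *ideal particle* $(t,\zeta,\lambda)$ is the solution of the full equations (3) with this $L$ and the same data as the guide at time $t$.

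Along the guide, $Lw(s)=\lambda\exp(-\int_0^sh)$. Within distance 1 of the guide in $(z,\xi,\ell)$, (12) therefore gives
$$P(0)\asymp1,\qquad E(t)^{-1}\le L\lesssim1,\qquad |\ell|\le3t+3,\qquad \nu\le m^2e^{-2s}E(s). \tag{13}$$
The implied constants are absolute. By Lemma 5, applied from time $t$ in both directions, and a continuity argument, the ideal particle stays within $O(m^2e^{-s})$ of its guide when $m$ is small.

Give the labels the measure $D(t)e^{-2t}\,dt\,d\zeta\,d\lambda$. For each integer $k\ge T_0$, push the part with $t\in[k,k+1)$ to time $0$ along the ideal particles. Convolve the result in $(z,w,\ell)$ with a nonnegative smooth mollifier of mass one and radius $\epsilon_k$. Call this density $F_k(0)$, and transport it by (3). From now on, *particles* are these displaced trajectories. Each is followed until its guide stops.

For a particle and its ideal particle, the terms containing $\nu$ differ by at most $m^2e^{-2s}E(s)(d+\epsilon_k)$. Lemma 5 and Gronwall's inequality give $d(s)\le E(s)\epsilon_k$. Guides in packet $k$ stop before time $2k$, so we set
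$$\epsilon_k=\eta(2k)^2/(2E(2k))=e^{-o(k)}.$$
For all sufficiently small $m$, uniformly in $Y$,
$$\text{every particle is within }\eta(s)^2\text{ of its guide in }(z,\xi),\text{ and }\nu\le\eta(s). \tag{14}$$
In particular, particles stay in $z>-2$, and they have left $z\le Z_2$ for good when their guides stop.

**Smoothness.** The function $F_k(0)$ is a mollification of a measure of mass at most $D_*e^{-2k}$. By (13), on its support $P\asymp1$ and $e^{-o(k)}\le L\lesssim1$. Each derivative of $f_k=F_k/(8\pi^2L^4)$ in $(z,P,p_\perp)$ costs only a fixed power of $\epsilon_k^{-1}$ and $L^{-1}$. Hence, for every $N$,
$$\|f_k(0)\|_{C^N}\le C_N\,e^{-2k+(N+1)o(k)}. \tag{15}$$
So $f(0)=\sum f_k(0)$ is nonnegative, smooth and compactly supported, with $P\asymp1$ on its support.

**Bounds on the sources.** In the variables $(t,z,\ell)$ on the section $w=1/\sqrt3$, the label measure has density at most $2D_*e^{-2t}/\eta(t)$. Along an ideal particle, $\dot w/w\le-c/2$ for $s\le t$. The section is therefore transverse, and different labels give different trajectories.

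The flow preserves volume, and mollification does not increase the sup norm. Thus $\|F_k\|_\infty\le C(k)e^{-2k}$ for a local constant $C$. By (11), (13) and (14), on $z\le Z_2$,
$$\sum_i\sigma_i\le\sum_{k\ge s-C(s)}C(k)\,k\,\exp\Big(2(s-k)+3\int_{\min(s,k)}^k\gamma\Big)\le\Lambda_1(1+s)^{5/4}. \tag{16}$$
The last step uses $\gamma\to0$ and (S). The number $\Lambda_1$ depends on the schedule but not on $\Lambda_0$. We may therefore fix $\Lambda_0$ large in terms of $\Lambda_1$ and the schedule, and only then fix $\epsilon_k$ and $m$.

### The fixed point

Let $\mathcal TY$ be $(\frac13,3,2)$ plus the integral from $-2$ of the right side of (4), evaluated on $Y$ with sources $\sigma_i\mathbf 1_{\{z\le Z_2\}}$. Let $\Pi$ truncate each component to $[Y^0-\delta/2,Y^0+\delta/2]$. By (16), $\Pi\mathcal T$ maps the closed convex set $\mathcal K$ into itself.

Give $\mathcal K$ the topology of locally uniform convergence. Guides, ideal particles, mollified data and their transports depend continuously on $Y$, because the vector fields are uniformly locally Lipschitz. Each $F_k$ is Lipschitz on $z\le Z_2$ for bounded times, uniformly in $Y$. The series in (16) converges uniformly for bounded times. Hence $\Pi\mathcal T$ is continuous, with relatively compact image.

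The Schauder–Tychonoff theorem gives a fixed point $Y=\Pi\mathcal TY$. The truncation interval contains $\bar Y$, so
$$|Y-\bar Y|\le|\mathcal TY-\bar Y|. \tag{17}$$

## 5. The truncation is inactive

**Proposition 6.** For each $D_1<D_*$ there is $\epsilon_0>0$, independent of $\eta$, the schedule, $m$ and the fixed point, with the following property. Suppose that $D(s_0)\le D_1$ and that $\eta,D'\le\epsilon_0$ for $s\ge\max(0,s_0-1/\epsilon_0)$. Then:

(a) $|\mathcal TY-\bar Y|\le\delta/4$ for $s=s_0$ and $z\le Z_1$;

(b) every particle at $(s_0,Z_1)$ has age and $w^{\pm1}$ at most $C_0$.

*Proof.* For $z\le Z_2$,
$$A_{1,2}(s,z)=\int D(t)e^{2(s-t)}\big\langle w^{\pm1}\mathbf 1_{\{z_{\rm particle}(s)\le z\}}\big\rangle\,dt,\qquad A_3\le\eta A_1, \tag{18}$$
where the brackets average over $\zeta,\lambda$ and the displacement. By (11), (S) and $\gamma\le1$, the labels $t\ge s+\tau$ contribute at most $C(s)e^{-\tau/4}$. In particular $A_i\le C(s)$. These constants are independent of $\eta$.

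Subtract the profile equations from the definition of $\mathcal TY$, and integrate $\int\bar\rho^2\,d(A_i-\bar A_i)$ by parts. By (17) and Gronwall's inequality in $z$,
$$|\mathcal TY-\bar Y|(s,z)\le C(s)\sup_{z'\le z}\sum_i|A_i-\bar A_i|(s,z'). \tag{19}$$

Suppose the proposition fails along a sequence with $\epsilon_0\to0$. Passing to a subsequence, $D(s_0)\to D_\infty$. From now on, bars and local constants refer to $D_\infty$. For $z<Z_2$ put
$$\mathfrak e(z)=\sup_{S<\infty}\ \limsup\ \sup_{|s-s_0|\le S,\ z'\le z}|\mathcal TY-\bar Y|(s,z'),$$
where the limsup is along the sequence. This function is finite and nondecreasing, and $\mathfrak e(-2)=0$. We show that it vanishes identically.

If $D_\infty=0$, this follows from (18) and (19). Otherwise $s_0\to\infty$. Suppose that $z_*=\sup\{z:\mathfrak e(z)=0\}<Z_2$. Put $z^\dagger=z_*+\epsilon$ and $\mathfrak e=\mathfrak e(z^\dagger)$, with $\epsilon$ small. If $z_*<z_H$, take $z^\dagger<z_H$. Constants below may depend on $z_*$ but not on $\epsilon$.

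A *limit curve* is a subsequential locally uniform limit of guides with $t-s_0$ bounded, parametrised by age. By (14), the particles have the same limits. By Proposition 3(d), each branch of a limit curve agrees with the profile trajectory until it reaches $z_*$. If $z_*\ge z_H$, the past branch never does so, and it agrees with the profile for all negative ages.

Consider a branch that reaches $z_*$. Let $\tau\ge0$ be the age elapsed since then, measured backwards on the past branch.

*The branch leaves $z\le z^\dagger$ by $\tau=C\sqrt\epsilon$ and does not return.* In $[z_*,z^\dagger]$ it satisfies
$$|2\dot z-w^{-2}+\bar U(z_*)|\le6\epsilon .$$
If $z_*>-2$, it enters with nonzero speed and exits by $\tau=C\epsilon$. If $z_*=-2$, then $|w^{-2}-3|\asymp\tau$, because $c\le h\le3$. So it exits at $\tau\asymp\sqrt\epsilon$.

The future branch cannot return, by the lower bounds on $\dot z$ in the proof of Lemma 4. On the past branch, $w^{-2}\le\bar U(z_*)-\sqrt\epsilon/C$ at exit, and $w^{-2}$ keeps decreasing backwards. In the limit, $U\ge\bar U(z_*)-12\epsilon$ for $z\le z^\dagger+\epsilon$. This prevents a return.

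*Comparison with the profile.* Until exit, the differences from the profile trajectory at the same age satisfy
$$|\Delta\dot z|\le C(|\Delta z|+|\Delta\xi|+\mathfrak e\tau),\qquad |\Delta\dot\xi|\le\mathfrak e+C|\Delta z|/\tau .$$
The first inequality holds because the limiting error in $U$ is at most $2\mathfrak e(z-z_*)_+$. The second follows from Proposition 3(d), since $\bar z+2\ge\tau^2/C$.

Let $N(\tau)=\sup_{[0,\tau]}|\Delta\xi|$. The first inequality gives $|\Delta z|\le C\tau(N+\mathfrak e\tau)$. The second and Gronwall's inequality then give
$$|\Delta\xi|\le C\mathfrak e\tau,\qquad |\Delta z|\le C\mathfrak e\tau^2 .$$
On the profile branch, $|\bar z(\tau)-\bar z(\tau')|\ge|\tau-\tau'|(\tau+\tau')/C$. So the ages at which the two curves cross any level $z\le z^\dagger$ differ by at most $C\mathfrak e\sqrt\epsilon$.

*Conclusion.* For every limit curve, the indicators in (7) and (18) agree outside a common set of ages of measure at most $C\mathfrak e\sqrt\epsilon$. Where both equal one, the weights agree exactly, except on a bounded set of ages where they differ by at most $C\mathfrak e\sqrt\epsilon$.

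The uniform tail bound lets us apply the reverse Fatou lemma in (18). With (19) this gives $\mathfrak e\le C\sqrt\epsilon\,\mathfrak e$. So $\mathfrak e(z^\dagger)=0$ for small $\epsilon$, contradicting the definition of $z_*$.

Thus the fields converge to the profile on $z<Z_2$, and so do the trajectories, by Proposition 3(d). Both (a) and (b) therefore hold far along the sequence, a contradiction. ∎

We now finish choosing the parameters. Take $0=D_0<D_1<\cdots\uparrow D_*$, and let $\epsilon^{(i)}$ be decreasing constants given by Proposition 6 for $D_i$. For $D\ge D_i$ require
$$\eta\le\epsilon^{(i+2)},\qquad D'\le\epsilon^{(i+2)}\min(1,D_{i+1}-D_i).$$
Then the proposition applies at every $s_0$. Hence $Y=\mathcal TY$ on $z\le Z_1$, and $(Y,f)$ solves the reduced system there for all $s\ge0$.

## 6. The exterior

Take the smooth datum $f(0)$ of the fixed point. On $s=0$ outside the matter, $n$ and $M$ are constant, and $M\le1$ because $\delta|_{D=0}$ is small. Apply Lemma 2 with $\Gamma$ starting at an arbitrarily large radius.

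Particles cross $z=Z_1$ only outwards. So in $z\le Z_1$ this smooth solution equals the one just constructed. We show that it exists for all $s$.

In $\mathcal X=\{Z_1\le z\le\Gamma\}$ make the bootstrap assumptions
$$n>0,\qquad \mu\le\tfrac12,\qquad M\le2C_1\ \text{ where } r\le4 .$$
In this section $C$ and $C_1$ are local constants determined by $C_0$ alone. This allows $\rho_1$ to have been chosen small in terms of them.

**Fields.** By (5), $M\ge0$ is nondecreasing in $z$, and $n\le1$. The Hawking mass $e^{-s}M/2$ is nonincreasing along the untrapped ingoing ray $\Gamma$, by the dominant energy condition. So $e^{-s}M\le1$.

It follows that $\mu\le1/r\le1/4$ where $r\ge4$, and $\mu\le2C_1\rho_1\le1/4$ where $r\le4$. Splitting the integral in the same way gives $\int\rho\,dM\le1/2$ on each cone in $\mathcal X$.

By (5), $-n_z/n\le2\rho M_z$. Hence
$$n\ge1/(3C_0). \tag{20}$$
The $z$-length of $\mathcal X$ is therefore at most $C\rho_1$. So are $b=(1-\mu)\rho/n$ and $\int\rho^2(\sigma_2+\sigma_3)\,dz$. By (4), $|h|\le4$, and also $0<b\le1$.

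Every future-directed causal curve in $\mathcal X$ has $\dot r\ge-rb/2\ge-3C_0e^{-s}$. Put
$$R=5+\int_0^\infty3C_0(s)e^{-s}\,ds<\infty .$$
A particle that reaches $r\ge R$ never returns to $r\le4$. Likewise $\Gamma$ stays at large radius, outside $Z_1$.

**Particles.** Put $\kappa=m^2r^2/L^2$ and $W=(1+\kappa)/w$. Using $2\partial_s\log r=Ua-b$, equations (3) give
$$\frac{\dot W}W=h-\frac{b\kappa}{1+\kappa},\qquad \frac{\dot r}r=\frac{nW^2}{2\rho(1+\kappa)}-\frac b2 . \tag{21}$$

A particle entering $\mathcal X$ at time $s_1$ has label $t\le s_1$. By (13), we may take $m$ so small that for all such particles
$$m^2Re^{-s_1}/L^2\le\rho_1(s_1)^2/16 .$$
Then $\kappa\le1$ at entry. For one further unit of time, Proposition 6(b) and (21) give $W^{\pm1}\le C$, and we have $\rho^2(1+\kappa)\le C\rho_1^2$. The first term in $\dot r/r$ dominates, so $r$ increases and
$$ds\le Ce^{-s_1}\big(r^{-2}+m^2/L^2\big)\,dr .$$
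The particle starts at $r\ge e^{-s_1}/\rho_1$. It therefore reaches $r\ge R$, or leaves through $\Gamma$, within time $C\rho_1<1$.

**Closing the bootstrap.** All particles in $\mathcal X\cap\{r\le4\}$ thus have age at most $C$, and satisfy $W\le C$ and $\rho^2w\le C$. The weight in $\sigma_2+\sigma_3$ is $W$. Integrating (5) in this region gives
$$M\le C_0+C\int_{s-C}^sD_*e^{2(s-t)}\,dt=:C_1 .$$
This defines $C_1$, and all the bootstrap assumptions are improved.

On a bounded time interval, $r$ is bounded and only finitely many packets enter $\mathcal X$. By (21), $W^{\pm1}$ is bounded, and hence so is $P^{\pm1}$. Lemma 2 continues the solution for all $s$.

Letting the initial radius of $\Gamma$ tend to infinity, we obtain a smooth Einstein–Vlasov solution of the form (6) on
$$\{-1\le u<0,\ 0\le r<\infty\}.$$
It satisfies $0\le\mu<1$ and (20) everywhere.

## 7. Proof of the theorem

**Cauchy data.** By (6), the slices of constant Schwarzschild time are the curves
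$$dr/du=-(1-\mu)/n. \tag{22}$$
Let $\Sigma$ be the slice leaving the centre at $u=-1/4$. For $s\le2$ we have $D=0$, and there is no matter in $\mathcal X$. So $\mu$ and $1-n$ are as small as we wish there.

Consequently $\Sigma$ meets the cone $u=-1$ near $r=3/4$. The matter on that cone lies near $z=-1$, that is, near $r=1/2$. By Birkhoff's theorem we can continue $\Sigma$ as a static slice of Schwarzschild spacetime, and attach the Schwarzschild region between it and the cone $u=-1$.

The data on $\Sigma$ have all the stated properties. Let $\mathcal M$ be the resulting spacetime to the future of $\Sigma$. Along a past-directed causal curve in $u\ge-1$, $u$ is nonincreasing and $r$ is bounded, by (6) and (20). Hence $\Sigma$ is a Cauchy surface for $\mathcal M$.

**Curvature.** In spherical symmetry the Kretschmann scalar is
$$R_2^2+8r^{-2}\nabla_A\nabla_Br\,\nabla^A\nabla^Br+4\mu^2r^{-4},$$
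where $R_2$ and $\nabla_A$ refer to the two-dimensional quotient. The middle term is nonnegative, since the null energy condition gives both null components of the Hessian of $r$ the same sign.

The curve $z=z^-(s)$ is timelike. On it $r\le e^{-s}/c(s)\to0$, so it has finite length. By Proposition 3(b), $\mu\ge1/2$ on it for large $s$. The Kretschmann scalar is then at least $r^{-4}$. Proper time at the centre is $u<0$. This proves statement 3 for $\mathcal M$.

**Maximality.** Suppose the maximal development were larger than $\mathcal M$. It is spherically symmetric, so some ingoing radial ray of $\mathcal M$ would have an endpoint $q$ outside $\mathcal M$. Along this ray $s\to\infty$.

The ray stays in $z\ge z^-$. Otherwise $\dot z=-U/2\le-c/2$ would carry it into the flat region and to the centre at finite $s$. The compact set $J^-(q)\cap J^+(\Sigma)$ therefore contains points $(s,z^-(s))$ with $s$ arbitrarily large. This contradicts the curvature blow-up. Hence $\mathcal M$ is maximal.

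**Null infinity.** We have shown that $\mu<1$ and that every outgoing radial ray reaches $r=\infty$. By Raychaudhuri's equation, $r$ is concave in the affine parameter, so these rays are complete. This proves statement 1.

On the Schwarzschild part of the cone $u=-1$, a parallel ingoing null vector $\underline L$ can be normalised so that $\underline Lr=-(1-\mu)\le-1/2$. Along the geodesic it generates, $r$ is concave and decreases in total by less than $R$. The affine length is therefore at most $2R$, however large the initial radius. This proves statement 2.

**Schwarzschild time.** By (20) and (22), every slice leaving the centre at some $u\in[-1/4,0)$ meets the cone $u=-1$ at radius at most $R$. On the vacuum part of that cone, Schwarzschild time equals the tortoise coordinate plus a constant. These slices therefore fill a bounded interval $[0,T)$ of Schwarzschild time.

Along a slice, $dz/ds=-(Ua+b)/(2a)$, which is at most $-c/2$ on $[-2,z^-]$. So the slice through any point $(s,z^-(s))$, followed inwards, reaches the flat region and then the centre at some $u<0$. For large $s$ these points thus lie on slices with time less than $T$. The curvature is unbounded on them, which proves statement 4. ∎
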